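\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pl}{\mathfrak l}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\Q}{\mathcal Q}
\newcommand{\A}{\mathcal A}
\newcommand{\PP}{\mathcal P}
\newcommand{\I}{\mathcal I}
\newcommand{\mx}[1]{\lvert #1\rvert_\infty}

\begin{document}

\title{Orthogonal mates for Latin rectangles with two missing rows and for quasirandom Latin squares}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that, for large $n$, every $m\times n$ Latin rectangle with $m\le n-2$ has an orthogonal mate, and that every $(n-1)\times n$ Latin rectangle has one after $o(n)$ cells are removed from a single row. For squares we show that all obstructions are abelian: a large Latin square with no orthogonal mate has a non-trivial approximate homomorphism to the circle group. In particular, every large quasirandom Latin square has an orthogonal mate.
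\end{abstract}

\section{Introduction}

Our starting point is a question left open by H\"aggkvist and Johansson \cite{HJ}. It can be put as follows.
\begin{quote}
How many rows may a Latin rectangle with $n$ columns have and still be certain to possess an orthogonal mate? Is there an $(n-1)\times n$ Latin rectangle without one?
\end{quote}
Hilton had asked in 1991 whether $n/2$ rows are always allowed. H\"aggkvist and Johansson proved that $(1-\eta)n$ rows are, for fixed $\eta>0$ and large $n$, and they observed that their method could not reach $n-\sqrt n$ rows. At the other end, $n$ rows are too many, since there are Latin squares without an orthogonal mate of every order $n>3$ \cite{WW}.

We show that for large $n$ the answer to the first question is $n-2$ or $n-1$, and that the second value is missed by at most $o(n)$ cells. We also show that a square without a mate must have a rather special structure.

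These problems are decomposition versions of the conjectures of Ryser, Brualdi and Stein on transversals. After work of Keevash, Pokrovskiy, Sudakov and Yepremyan \cite{KPSY}, Montgomery \cite{Mont} proved that every large Latin square has a partial transversal with $n-1$ cells. Montgomery, Pokrovskiy and Sudakov \cite{MPS} had found $(1-o(1))n$ disjoint partial transversals with $(1-o(1))n$ cells each. Eberhard, Manners and Mrazovi\'c \cite{EMM} counted the transversals of squares that are quasirandom in a spectral sense. Bowtell and Montgomery \cite{BM} proved that a uniformly random Latin square has an orthogonal mate with probability $1-o(1)$. The theorems just quoted from \cite{Mont} and \cite{BM} follow from our results, and we use neither in the proofs.

\subsection{The results}

An $m\times n$ \emph{Latin rectangle} has $n$ symbols, with no repetition in any row or column. A \emph{partial transversal} is a set of cells no two of which share a row, a column or a symbol. It is a \emph{transversal} if it has $m$ cells. An \emph{orthogonal mate} amounts to a partition of the cells into $n$ transversals. Put $\sigma=10^{-10}$.

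\begin{thm}\label{rect}
Let $n$ be sufficiently large, and let one row of an $(n-1)\times n$ Latin rectangle be prescribed. Then we can remove at most $n^{1-\sigma}$ cells from this row so that the remaining cells of the rectangle can be partitioned into $n$ partial transversals.
\end{thm}

Each of the $n$ parts meets every other row. A rectangle with at most $n-2$ rows extends to one with $n-1$ rows, and we may prescribe one of the new rows. This gives the following.

\begin{cor}
For sufficiently large $n$, every $m\times n$ Latin rectangle with $m\le n-2$ has an orthogonal mate, and every $(n-1)\times n$ Latin rectangle has at least $n-n^{1-\sigma}$ disjoint transversals.
\end{cor}

An \emph{approximate character} of a Latin square of order $n$ is a map $\phi$ from its rows, columns and symbols to the complex unit circle with two properties. First,
\[
|\phi(r)\phi(c)\phi(s)-1|\le n^{-\sigma}
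\]
for all but $n^{2-\sigma}$ cells $(r,c,s)$. Secondly, the means of $\phi$ over the rows, over the columns and over the symbols all have modulus at most $n^{-\sigma}$.

\begin{thm}\label{square}
Every Latin square of sufficiently large order has an orthogonal mate or an approximate character.
\end{thm}

The classical squares without mates illustrate the second alternative. The table of a cyclic group of even order has an exact character. In Mann's squares \cite{Mann}, of order $4t+1$ with a subsquare of order $2t$, we can take $\phi=1$ on the rows, columns and symbols of the subsquare and $\phi=-1$ elsewhere.

\begin{cor}\label{quasi}
Let $n$ be sufficiently large. Suppose that, for all sets $R,C,S$ of rows, columns and symbols of a Latin square of order $n$, the number of cells in $R\times C\times S$ is within $n^2/100$ of $|R||C||S|/n$. Then the square has an orthogonal mate.
\end{cor}

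Indeed, a function into the unit disc is a combination of indicator functions whose coefficients have total modulus at most $4$. So the mean of $\phi(r)\phi(c)\phi(s)$ over the cells is within $64/100$ of the product of the three means, which excludes an approximate character. By a theorem of Kwan and Sudakov \cite{KS}, almost all Latin squares satisfy the hypothesis of Corollary~\ref{quasi}, even with $o(n^2)$ in place of $n^2/100$.

\begin{rem}
We do not decide whether every large $(n-1)\times n$ rectangle has an orthogonal mate. By Theorem~\ref{square}, the square that completes a counterexample has an approximate character. No attempt has been made to optimise $\sigma$, and the proofs say nothing about small $n$.
\end{rem}

The plan of reserving, absorbing, boosting and covering comes from design theory \cite{GKLO,DP,Kee}, and \S\ref{elim} adapts the splitting and elimination scheme of Keevash \cite{Kee}. Sparse systems of corrections between pairs of transversals were used by Bowtell and Montgomery \cite{BM}. The procedure in \S\ref{carry} is modelled on Montgomery's addition structure \cite{Mont}, and Lemma~\ref{ladder} uses Janzer's method of counting closed walks \cite{Jan}.

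We believe that two elements are new. The first is Lemma~\ref{good}, which finds in an arbitrary Latin square a set of almost all the cells that contains enough trades to run the absorption entirely inside it. The second is the reduction of the remaining obstructions to polylogarithmically many integer equations for each transversal. These equations can be solved without identifying an underlying group.

\subsection{Lines, cells, slots and points}

Fix a Latin square of order $n$. Its rows, columns and symbols are called \emph{lines}, and $V$ is the set of the $3n$ lines. We identify a cell with the set of its three lines. Each line lies in $n$ cells, and two cells share at most one line.

Let $\K$ be a set of $n$ \emph{colours}. A \emph{slot} is a pair $(v,k)\in V\times\K$, and a \emph{site} is a cell or a slot. A \emph{point} is a pair $(e,k)$ of a cell and a colour. It \emph{covers} four sites, namely $e$ and the slots $(v,k)$ with $v\in e$. Two distinct points share at most one site. A \emph{packing} is a set of points no two of which share a site. Thus a packing is a partial colouring of the cells in which every colour class is a partial transversal.

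We identify sets with their indicator vectors and elements with unit vectors. We write $|u|_1$ and $\mx u$ for the usual norms, and $\lfloor u\rfloor$ for coordinatewise rounding. For $u\in\RR^V$ let $u\otimes k=\sum_v u(v)\,(v,k)$. A vector $\rho$ indexed by the sites is written $\rho=\rho_E+\sum_k\rho_k\otimes k$, where $\rho_E$ is indexed by the cells and $\rho_k\in\RR^V$. Define linear maps by
\[
\partial e=\sum_{v\in e}v,\qquad \nabla(e,k)=e+\partial e\otimes k .
\]
We call $\rho$ \emph{$\Delta$-balanced} if $\mx{\sum_k\rho_k-\partial\rho_E}\le\Delta$ and, for each $k$, the sums of $\rho_k$ over the rows, the columns and the symbols differ by at most $\Delta$. Every vector in the image of $\nabla$ is $0$-balanced. A vector $u\in\ZZ^V$ has \emph{excess} $j$ if its sum over the columns and its sum over the symbols both exceed its sum over the rows by $j$.

A set of sites is \emph{$\theta$-sparse} if each line and each colour occurs in at most $\theta n$ of them. A \emph{$\theta$-obstacle} consists of at most $\theta n$ lines together with a $\theta$-sparse set of cells. A \emph{trade} is a pair $(P,Q)$ of disjoint partial transversals with $\partial P=\partial Q$. It is a trade \emph{through} $(e,f)$ if $e\in P$ and $f\in Q$. A trade through $(e,f)$ \emph{avoids} an obstacle $F$ if it uses no cell of $F$ other than $e,f$ and no line of $F$ outside $e\cup f$.

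\subsection{Asymptotic notation and probabilistic preliminaries}

We always assume that $n$ is large, and we put
\[
\e=n^{-10^{-8}},\qquad \delta=\e^{10},\qquad p=\delta^{100}=n^{-10^{-5}} .
\]
The symbol $\pl$ abbreviates $(\log n)^{O(1)}$, and different occurrences may stand for different powers. All implicit constants are absolute.

We use the inequalities of Chernoff, Hoeffding and McDiarmid, Hall's theorem and the Ford--Fulkerson theorem. The only other tool needed for the two theorems is the following special case of \cite[Theorem 1.2]{EGJ}.

\begin{thm}[Ehard, Glock and Joos]\label{nibble}
Let $\Delta$ be large. Let $\mathcal H$ be a $4$-uniform hypergraph with at most $\Delta^4$ edges and maximum degree at most $\Delta$, in which any two vertices lie in at most one edge. Let at most $\Delta^4$ functions $\omega:E(\mathcal H)\to[0,3]$ be given, each of total weight $\omega(\mathcal H)\ge3\Delta^{3/2}$. Then there is a matching $M$ with $\omega(M)=(1\pm\Delta^{-1/1600})\,\omega(\mathcal H)/\Delta$ for each of them.
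\end{thm}

\subsection{The colouring procedure}

We now state the lemmas on which both theorems rest. The first discards the lines and cells that lie in too few trades.

\begin{lem}\label{good}
Given any two rows, there are a set $V_0$ of lines, containing neither of these rows, and a set $\G$ of cells contained in $V_0$, with the following properties.
\begin{enumerate}
\item[\rm(G1)] $V\setminus V_0$ has at most $\e n$ elements, and it has as many columns as symbols. Each line of $V_0$ lies in at most $\e n$ cells outside $\G$.
\item[\rm(G2)] If two distinct cells $e,e'\in\G$ share a line and $F$ is a $\delta$-obstacle, then there is a trade through $(e,e')$ that consists of $O(\log n)$ cells of $\G$ and avoids $F$.
\end{enumerate}
\end{lem}

The members of $V_0$ and $\G$ are called \emph{good}, and the other lines and cells \emph{bad}. A slot is good if its line is good, and a point is good if its cell is good. A \emph{pair} $(c,s)$ consists of a good column and a good symbol. For $u\in\ZZ^{V_0}$ define
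\[
\|u\|=\min\{\,|\xi|_1:\ \xi\in\ZZ^{\G},\ \partial\xi=u\,\},
\]
with $\|u\|=\infty$ if there is no such $\xi$. In the table of an abelian group, a vector of lines has a sum in the group. The map $\psi$ of the next lemma replaces this sum in an arbitrary square.

\begin{lem}\label{coord}
\begin{enumerate}
\item[\rm(a)] There is a family $\mathcal M$ of at most $n^2$ matchings, each consisting of at least $(1-3\e)n$ pairs, with the following property. For every $u\in\ZZ^{V_0}$ of excess $1$ there is $M(u)\in\mathcal M$ such that $\|u-c-s\|=O(|u|_1)$ for all $(c,s)\in M(u)$.
\item[\rm(b)] There are a set $W$ of $O(\log n)$ good lines, including the three lines of some good cell, and a linear map $\psi:\ZZ^{V_0}\to\ZZ^W$ that fixes $\ZZ^W$, such that $\mx{\psi(v)}\le1$ and $\|v-\psi(v)\|\le\pl$ for all $v\in V_0$.
\item[\rm(c)] There are a matrix $B$, with $h\le\pl$ columns $b_j=\psi(\partial e_j)$ where $e_j\in\G$, and a linear map $\beta:\ZZ^\G\to\ZZ^h$, such that $\psi(\partial e)=B\beta(e)$ and $\mx{\beta(e)}\le1$ for all $e\in\G$.
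\end{enumerate}
\end{lem}

It follows that $\psi$ preserves excess, that each $b_j$ has excess $0$, and that $\|b_j\|\le\pl$. Next we set aside a \emph{reserve} $X$ and an \emph{absorber} $\A$.

\begin{lem}\label{absorb}
There are a set $X$ of good sites and a packing $\A$ of good points, covering no site of $X$, such that $X\cup\nabla\A$ is $\delta$-sparse and the following hold.
\begin{enumerate}
\item[\rm(X1)] $X$ is $n^{2/3}$-balanced, $\mx{\beta(X_E)-p\beta(\G)}\le n^{5/3}$, and for every colour $k$ we have $\mx{\psi(X_k)-\frac pnB\beta(\G)}\le n^{2/3}$.
\item[\rm(X2)] Every good site is covered by at least $p^3n/2$ good points whose other three sites lie in $X$.
\item[\rm(X3)] Suppose that $L\subseteq X$ and $x_k\in\ZZ^h$, $k\in\K$, satisfy
\[
\sum_kL_k=\partial L_E,\quad \psi(L_k)=Bx_k,\quad \sum_kx_k=\beta(L_E),\quad \mx{x_k}\le3pn .
\]
Then some packing covers exactly the sites of $L\cup\nabla\A$.
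\end{enumerate}
\end{lem}

Then we colour the bad cells. A \emph{precolouring} is a packing $\PP\supseteq\A$ that covers no site of $X$, uses each colour at most $5\e n$ times, and has no good point outside $\A$. The last lemma reduces the completion of a precolouring to arithmetic. In it, $T_k$ is the set of good lines that colour $k$ is going to miss.

\begin{lem}\label{complete}
Let $U$ be the set of good sites not covered by a precolouring $\PP$, and suppose that $U$ is $2$-balanced. Then there are vectors $\bar y_k\in\RR^h$ with
\begin{equation}\label{ybar}
\mx{\psi(U_k)-B\bar y_k}=O(n^{2/3}),\qquad \mx{\beta(U_E)-\textstyle\sum_k\bar y_k}=O(n^{5/3}),
\end{equation}
for which the following holds. Suppose that sets $T_k\subseteq U_k\setminus X_k$ of size at most $4$ and vectors $y_k\in\ZZ^h$ satisfy
\begin{equation}\label{goal}
\begin{gathered}
\sum_k(U_k-T_k)=\partial U_E,\qquad \psi(U_k-T_k)=By_k,\\
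\sum_ky_k=\beta(U_E),\qquad \mx{y_k-\bar y_k}\le pn .
\end{gathered}
\end{equation}
Then some packing covers all good cells and all cells covered by $\PP$.
\end{lem}

These four lemmas are proved in Sections 2--5. In Section 6 we solve \eqref{goal} for rectangles, using the freedom in the choice of the sets $T_k$. In Section 7 we solve it, with $T_k=\emptyset$, for squares that have no approximate character.

\subsection{The colouring of the bad cells}\label{pre}

Let $\mathcal E\supseteq\G$ be the set of cells that we wish to colour. Suppose that each bad line $v$ is given a set $O_v$ of colours to be omitted, where $n-|O_v|$ is the number of cells of $\mathcal E$ on $v$, and where either $O_v=\K$ or $|O_v|=o(n)$. We claim that there is a precolouring whose bad cells are exactly those of $\mathcal E$, and which uses exactly the colours outside $O_v$ on each bad line $v$.

Start from $\A$. Call a slot $(u,k)$ \emph{blocked} if it lies in $X$, or is already covered, or $u$ is bad and $k\in O_u$. Treat the bad lines $v$ with $O_v\ne\K$ one at a time. When $v$ is treated, the uncoloured cells of $\mathcal E$ on $v$ are as numerous as the unblocked slots on $v$, and there are $(1-o(1))n$ of each. The other two lines of such a cell have not been treated, so they have $o(n)$ blocked slots. Each colour has $O(\e n)$ blocked slots. By Hall's theorem we can therefore colour all these cells without using a blocked slot.

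At most $\e n^2$ bad cells remain, and all their lines are good. Colour them greedily, avoiding blocked slots and avoiding colours that have been used $3\e n$ times in this second phase. This excludes at most $n/3+O(\e n)$ colours at each step, which proves the claim.

\section{The proof of Lemma~\ref{good}}

In this section $t=\lceil\log n\rceil$.

\subsection{Trades from closed walks}

\begin{lem}\label{ladder}
Let $\mathcal L$ be a set of at least $\delta^{1/3}n^3$ ordered couples $(e,f)$ of distinct cells with the same symbol, each provided with a $2\delta$-obstacle $F_{ef}$. Then there are $2t$ members of $\mathcal L$ whose cells form a trade with the following property. For each of these members $(e,f)$ it is, up to interchanging its two sides, a trade through $(e,f)$ that avoids $F_{ef}$.
\end{lem}

\begin{proof}
Form a bipartite graph whose vertices are the $n^2$ ordered couples of rows and the $n^2$ ordered couples of columns. The member $((r,c,s),(r',c',s))$ of $\mathcal L$ gives an edge from $(r,r')$ to $(c,c')$. All degrees are at most $n$. Let $A$ be the adjacency matrix divided by $n$, give each walk of length $j$ the weight $n^{-j}$, and put $\tau_j=\operatorname{tr}A^{2j}$. The average degree is at least $\delta^{1/3}n$, so $\tau_t\ge\delta^{2t/3}$. H\"older's inequality, applied to the eigenvalues, gives
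\begin{equation}\label{holder}
\tau_{t-1}\le(2n^2)^{1/t}\tau_t^{1-1/t}=O(\delta^{-2/3})\,\tau_t .
\end{equation}

The last step of a walk \emph{introduces} two cells and three lines: the cells and the symbol of its edge, and the two lines of its final vertex. A walk of length $t+1$ is \emph{faulty} if one of these three lines has occurred earlier in the walk, or if one of these five objects belongs to the obstacle of an earlier edge. Among the steps from a given vertex, each line or cell is introduced by at most two, and all the cells introduced lie on the two lines of that vertex. Hence every walk of length $t$ has at most $\eta n$ faulty extensions, where $\eta=O(t\delta)$.

The total weight of the faulty walks from $z$ to $y'$ is
\[
A'(z,y')=\sum_yA^t(z,y)A(y,y')\pi(z,y,y'),
\]
where $\pi(z,y,y')$ is the proportion of the walks of length $t$ from $z$ to $y$ whose extension to $y'$ is faulty. We have $\sum_yA(y,y')\pi(z,y,y')\le1$ and $\sum_{y'}A(y,y')\pi(z,y,y')\le\eta$. By the Cauchy--Schwarz inequality,
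\[
\sum_{z,y'}A'(z,y')^2\le\sum_{z,y,y'}A^t(z,y)^2A(y,y')\pi(z,y,y')\le\eta\tau_t .
\]
So the closed walks of length $2t$ whose first $t+1$ steps form a faulty walk have total weight
\[
\sum_{z,y'}A'(z,y')A^{t-1}(y',z)\le\sqrt{\eta\tau_t\tau_{t-1}}=O(\sqrt t\,\delta^{1/6})\,\tau_t ,
\]
by \eqref{holder}. There are $4t$ choices of a starting position and a direction, and the closed walks of length $2t$ have total weight $\tau_t$. Therefore some closed walk contains no faulty walk in either direction.

Any two of its edges or vertices lie in a common stretch of $t+1$ steps, and this stretch can be read in both directions. Hence the lines of its vertices and the symbols of its edges are all distinct, and for each of its edges $(e,f)$ it meets $F_{ef}$ only in $e$, $f$ and their lines. Let its edges be $(e_i,f_i)$, $1\le i\le2t$. Let $P$ consist of the $e_i$ with $i$ even and the $f_i$ with $i$ odd, and let $Q$ consist of the other cells. Every line that occurs lies in exactly one cell of $P$ and one of $Q$, so $(P,Q)$ is the required trade.
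\end{proof}

By symmetry, the lemma also holds with rows or columns in the role of the symbols.

\subsection{The deletion process}

We delete lines and cells one at a time, starting with the two given rows. When a line is deleted, so are all cells on it. Two present cells $e\ne f$ with a common line are \emph{linked} if, for every $2\delta$-obstacle, some trade through $(e,f)$ avoids it and consists of at most $4t$ present cells. Repeat the following for as long as possible.
\begin{enumerate}
\item[(i)] If more than $\e n/2$ cells on a present line have been rejected, delete this line. If it is a column, delete an arbitrary present symbol as well, and conversely.
\item[(ii)] Otherwise, if a present cell $e$ is linked to fewer than $2n/3$ cells on one of its lines, \emph{reject} $e$ and delete it.
\end{enumerate}

As long as there have been at most $\lceil\e^2n^2/30\rceil$ rejections, at most $\e n/2$ lines have been deleted. During this time, whenever (i) does not apply, each present line has lost at most $\e n$ cells. So at the moment when $e$ is rejected, there are at least $n/4$ present cells $f$ on one of its lines to which it is not linked. For each of them record an obstacle $F_{ef}$ that witnesses this.

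Suppose that the number of rejections reaches $\lceil\e^2n^2/30\rceil$. Then we have recorded at least $\e^2n^3/360\ge\delta^{1/3}n^3$ couples whose common lines are of the same kind. Apply Lemma~\ref{ladder}, and among the $2t$ couples obtained take one, $(e,f)$, for which $e$ was rejected first. All cells of the trade were present at that moment. This contradicts the choice of $F_{ef}$.

So the process stops earlier. Let $V_0$ and $\G$ be what remains. Then (G1) holds.

For (G2), let $e,e'\in\G$ share the line $v$. At least $n/3$ cells on $v$ are linked to both. Choose one, $f$, such that neither $f$ nor its other two lines belong to $F$. Take a trade $(P_1,Q_1)$ through $(e,f)$ that avoids $F$ and the lines of $e'$. Then take a trade $(P_2,Q_2)$ through $(f,e')$ that avoids $F$ and the lines of the first trade. The two trades have only the lines of $f$ in common. Hence $(P_1\cup(P_2\setminus\{f\}),\,(Q_1\setminus\{f\})\cup Q_2)$ is a trade as required. \qed

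\section{The proof of Lemma~\ref{coord}}

(a) Let $(c,s)$ be a pair, and fix a good cell $(r,c,x)$. Each row $r'$ determines cells $(r',c',x)$, $(r',y,s)$ and $(r,y,s')$, and
\[
c+s-c'-s'=\partial\big[(r,c,x)-(r',c',x)+(r',y,s)-(r,y,s')\big].
\]
As $r'$ varies, these three cells run once through the cells on the lines $x$, $s$ and $r$ respectively. So all three are good for at least $(1-3\e)n$ rows $r'$. The corresponding pairs $(c',s')$ form a matching $M_{cs}$, and they satisfy $\|c+s-c'-s'\|\le4$. Let $\mathcal M$ consist of the matchings $M_{cs}$.

Let $u$ have excess $1$. By adding at most $|u|_1$ vectors $\partial e$ with $e\in\G$, we make it non-negative. It is then a sum of $j$ rows, $j+1$ columns and $j+1$ symbols, where $j=O(|u|_1)$. If $j\ge1$, pick from this sum a row $r$ and two pairs $(c_1,s_1)$ and $(c_2,s_2)$. All but $7\e n$ of the cells $(r,c,s)$ are good and have $c$ covered by $M_{c_1s_1}$ and $s$ covered by $M_{c_2s_2}$. Take such a cell. Replace the two pairs by the members of their matchings that contain $c$ and $s$ respectively, and then subtract $r+c+s$. This lowers $j$ by one at a cost of at most $9$ cells. We end with a single pair $(c,s)$, and we take $M(u)=M_{cs}$.

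(b) Call a set of good lines \emph{independent} if no non-zero combination $u$ of them with coefficients in $\{0,\pm1\}$ has $\|u\|\le\log^2n$. Let $I$ be any set of $\lceil10\log n\rceil$ good lines. More than $n^2$ subsets of $I$ have the same numbers of rows, columns and symbols. Fix one of these subsets, $I_0$, and a pair $(c_0,s_0)$. For each such subset $I'$, part (a) gives a pair $(c,s)$ with $\|I'-I_0+c_0+s_0-c-s\|=O(\log n)$. Two subsets give the same pair, so $I$ is not independent.

Let $W$ be a maximal independent set together with the lines of one good cell. By maximality, each good line $v\notin W$ has $\|v-u\|\le\log^2n$ for some $u\in\{0,\pm1\}^W$. Put $\psi(v)=u$, and put $\psi(w)=w$ for $w\in W$.

(c) Choose a maximal list of good cells $e_1,\dots,e_h$ such that the vectors $b_j=\psi(\partial e_j)$ have distinct subset sums. Since $\mx{b_j}\le3$, we have $2^h\le(6h+1)^{|W|}$, and so $h\le\pl$. By maximality, $\psi(\partial e)$ is a combination of the $b_j$ with coefficients in $\{0,\pm1\}$ for every $e\in\G$. Let $\beta(e)$ be the vector of these coefficients. \qed

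\section{The proof of Lemma~\ref{absorb}}

We first find a sparse multiset $\Phi$ of signed points such that every $L$ as in (X3) equals $\nabla\Phi'$ for a submultiset $\Phi'$ of $\Phi$. Then we dispose of the negative signs.

\subsection{A lemma on flows}

\begin{lem}\label{flow}
\begin{enumerate}
\item[\rm(a)] Every non-empty finite set $I$ carries a graph $G(I)$ of maximum degree at most $1+\log_2|I|$ with the following property. Each $z\in\ZZ^I$ with sum zero is an integer combination of the vectors $i-j$, $ij\in G(I)$, with coefficients of modulus at most $2\mx z$.
\item[\rm(b)] Let $\Q=\{0,1\}^t$. Each integer matrix $z$ on $\Q\times\Q$ with zero row and column sums is an integer combination of the matrices $(a-a')\otimes(q-q')$, where $aa'$ and $qq'$ are edges of the cube, with coefficients of modulus at most $\mx z+O(t^3)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) At least $|S|$ edges leave any set $S$ of at most half the vertices of a cube. By the Ford--Fulkerson theorem, the cube therefore has the stated property, with the bound $\mx z$. In general, put a cube on more than half of $I$ and attach the other elements as leaves to distinct vertices.

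(b) Let $E_i$ be the operator that averages over the $i$th coordinate. On vectors with sum zero, the identity operator equals $\sum_i(1-E_i)E_{i-1}\cdots E_1$. Using this in both variables, we write $z$ as a real combination of the given matrices, with coefficients of modulus at most $\mx z$. Round the coefficients and subtract the resulting combination. The remainder has zero row and column sums, and its entries have modulus at most $t^2$.

For each $a$ with last coordinate $1$, let $a'$ be its neighbour with last coordinate $0$, and move row $a$ of the remainder onto row $a'$. By (a) for the cube, this amounts to subtracting a combination with coefficients $O(t^2)$. Do the same with the columns. What is left is a matrix on $\{0,1\}^{t-1}\times\{0,1\}^{t-1}$ with zero row and column sums and entries of modulus at most $4t^2$. We conclude by induction.
\end{proof}

\subsection{The reserve}

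Let $N=2^t$ lie between $p^{1/2}n$ and $2p^{1/2}n$, and identify a set of $N$ colours with $\Q=\{0,1\}^t$. Fix maps $\alpha:V_0\to\Q$ and $\kappa:\K\to\Q$ with fibres of size $O(p^{-1/2})$, where $\kappa$ is the identity on $\Q$.

Make the following random choices independently. Put each good cell in $X$ with probability $p$. Put each good slot $(v,k)$ in $X$ with probability $p\,d(v)/n$, where $d(v)\ge(1-\e)n$ is the number of good cells on $v$. Give each good cell $e$ a uniformly random colour $k(e)$. Let $Y$ be the multiset consisting of the slots of $X$ and the slots of the points $(e,k(e))$ with $e\in X_E$.

The expectations of $X_E$ and $X_k$ are $p\G$ and $\frac pn\partial\G$, so the expectation of $X$ is $0$-balanced. The points covering a given site have no other site in common. For fixed $a,q\in\Q$, the number of $(v,k)\in Y$ with $\alpha(v)=a$ and $\kappa(k)=q$ has mean $O(1)$, and it is a sum of independent variables bounded by $3$. By the inequalities of Chernoff and Hoeffding we may therefore fix an outcome in which $X$ is $4p$-sparse, (X1) and (X2) hold, and
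\begin{enumerate}
\item[(Y1)] each colour occurs in $\Theta(pn)$ members of $Y$;
\item[(Y2)] for all $a,q\in\Q$, at most $\pl$ members $(v,k)$ of $Y$ have $\alpha(v)=a$ and $\kappa(k)=q$.
\end{enumerate}
Put $K_v=\{k:(v,k)\in Y\}$ and $A_k=\{\alpha(v):(v,k)\in Y\}$. Then $|A_k|\ge pn/\pl$.

\subsection{Transfers between colours}

For each $w\in W$ choose distinct good cells $e_{w,a}$, $a\in\Q$, on the line $w$, and put $w^a=w-\partial e_{w,a}$. Extend this to a linear map $u\mapsto u^a$ on $\ZZ^W$, so that $\|u-u^a\|\le|u|_1$. A line lies in the support of at most $|W|$ of the vectors $w^a$. The \emph{transfers} are the non-zero vectors in the following list, where $v\in V_0$, $w\in W$ and $1\le j\le h$.
\begin{enumerate}
\item[(T1)] $(v-\psi(v)^{\alpha(v)})\otimes(k-l)$ for $kl\in G(K_v)$.
\item[(T2)] $b_j^a\otimes(k-\kappa(k))$ for $a\in A_k$, and $(w^a-w^{a'})\otimes(k-\kappa(k))$ for $aa'\in G(A_k)$.
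\item[(T3)] $b_j^a\otimes(q-q')$ and $(w^a-w^{a'})\otimes(q-q')$ for edges $aa'$ and $qq'$ of the cube.
\end{enumerate}
Each transfer has the form $u\otimes(k-l)$ with $\|u\|\le\pl$. Associate with it those couples $(a,q)$ for which $a$ is one of the superscripts in its formula and $q\in\{\kappa(k),\kappa(l)\}$. By (Y2), each couple is associated with at most $\pl$ transfers. A transfer whose support contains the slot $(v,k)$ is associated with $(a,\kappa(k))$ for one of at most $|W|+1$ values of $a$, which depend only on $v$. Hence each slot occurs in at most $\pl$ transfers, and each line or colour in at most $\pl N$.

\begin{lem}\label{integral}
If $L$ is as in {\rm(X3)}, then $z=L-\sum_{e\in L_E}\nabla(e,k(e))$ is an integer combination of transfers with coefficients of modulus at most $\pl$.
\end{lem}

\begin{proof}
We have $z_E=0$ and $\sum_kz_k=0$, and $|z(v,k)|$ is at most the multiplicity of $(v,k)$ in $Y$. For each $e\in L_E$ subtract $\beta(e)$ from $x_{k(e)}$. After this,
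\[
\psi(z_k)=Bx_k,\qquad\sum_kx_k=0,\qquad\mx{x_k}=O(pn).
\]
We reduce $z$ to zero in three steps, each of which uses coefficients of modulus at most $\pl$.

First, the vector $z(v,\cdot)$ is supported on $K_v$ and has sum zero. By Lemma~\ref{flow}(a), transfers (T1) therefore change $z$ into
\[
\sum_{a,k}(z_{ak})^a\otimes k,\qquad\text{where}\quad z_{ak}=\sum_{\alpha(v)=a}z(v,k)\psi(v)\in\ZZ^W .
\]
Here $\mx{z_{ak}}\le\pl$, $\sum_kz_{ak}=0$ and $\sum_az_{ak}=Bx_k$, and $z_{ak}=0$ unless $a\in A_k$.

Secondly, write $x_k=\sum_{a\in A_k}x_{ak}$ with integer vectors satisfying $\mx{x_{ak}}\le\pl$. The vectors $z_{ak}-Bx_{ak}$, $a\in A_k$, have sum zero. By Lemma~\ref{flow}(a), applied to each coordinate, $\sum_a(z_{ak})^a$ is therefore a combination of the vectors $b_j^a$ and $w^a-w^{a'}$ that occur in (T2). So transfers (T2) move it from colour $k$ to colour $\kappa(k)$. We are left with $\sum_{a,q\in\Q}(z'_{aq})^a\otimes q$, where $z'_{aq}=\sum_{\kappa(k)=q}z_{ak}$. With $x'_q=\sum_{\kappa(k)=q}x_k$ we have
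\[
\mx{z'_{aq}}\le\pl,\quad\sum_qz'_{aq}=0,\quad\sum_az'_{aq}=Bx'_q,\quad\sum_qx'_q=0,\quad\mx{x'_q}=O(N).
\]

Thirdly, in each of the $h$ coordinates, the matrix $(x'_q/N)_{a,q}$ has integer row and column sums. By the integrality of flows, its entries can be rounded without changing these sums. This gives integer vectors $x'_{aq}$ with $\mx{x'_{aq}}=O(1)$, $\sum_qx'_{aq}=0$ and $\sum_ax'_{aq}=x'_q$. By flows in the cube, transfers of the first kind in (T3) remove $\sum_{a,q}(Bx'_{aq})^a\otimes q$. In each coordinate, the matrix $(z'_{aq}-Bx'_{aq})_{a,q}$ has zero row and column sums. By Lemma~\ref{flow}(b), transfers of the second kind remove the rest.
\end{proof}

From now on we take $\pl$ copies of each transfer with each sign. Then the vector $z$ of Lemma~\ref{integral} is always the sum of a set of these copies.

\subsection{Greedy choices and exchanges}\label{greedy}

We shall choose points in five rounds, numbered $0$ to $4$. Each round has a list of tasks. A task has a \emph{root}, consisting of at most $\pl$ lines and colours, and it asks for at most $\pl$ points. Suppose that no line or colour lies in more than $\theta n$ roots, so that there are $O(\theta n^2)$ tasks. We treat them in turn, and we call a line or colour \emph{full} once it has occurred in $\sqrt\theta\,n$ choices of the current round. At most $\pl\sqrt\theta\,n$ lines and colours become full. We require each choice to avoid the full lines and colours outside its root. Then each line or colour occurs in at most $\pl\sqrt\theta\,n$ of the chosen points.

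In Round 0 we shall have $\theta=\pl p^{1/2}$, and each later round will have $\pl\sqrt\theta$ in place of the previous $\theta$. Call a site \emph{used} if it lies in $X$ or $Y$ or is covered by a point chosen so far. The set of used sites is then always $\pl p^{1/64}$-sparse, and $\pl p^{1/64}=o(\delta)$. So for any two colours $k,l$, the following form a $\delta$-obstacle $F(k,l)$: the used cells, the full lines, and the lines $v$ for which $(v,k)$ or $(v,l)$ is used.

Two kinds of choices are needed. The first is provided by the next lemma.

\begin{lem}\label{lift}
If $\|u\|\le\pl$ and $F$ is a $\delta$-obstacle, then $u=\partial\xi$ for some $\xi\in\ZZ^\G$ with $|\xi|_1\le\pl$ that uses no cell of $F$ and no line of $F$ outside the support of $u$.
\end{lem}

\begin{proof}
Start from a shortest $\xi$ with $\partial\xi=u$, regarded as a signed multiset. Replace each of its cells $e$ by $Q-(P-e)$, where $(P,Q)$ is given by (G2) for $e$ and some good cell $e'\notin F$ that meets it. Now no cell of $F$ occurs.

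On each row of $F$ outside the support of $u$ there are as many positive as negative cells. Match them, and cancel equal cells. Replace every other matched difference $e-e'$ by $(Q-e')-(P-e)$, with $(P,Q)$ as in (G2). The new cells use only lines outside $F$ and the columns and symbols of $e$ and $e'$. So the unwanted rows disappear. Do the same for the columns, and then for the symbols. Each of these four stages multiplies the length by $O(\log n)$.
\end{proof}

For the second kind, let $x\ne x'$ be good points that share a site. An \emph{exchange for $(x,x')$} consists of two packings $P\ni x$ and $Q\ni x'$ of $O(\log n)$ good points, with $\nabla P=\nabla Q$, such that all their sites outside $x$ and $x'$ are so far unused. Its root consists of the lines and colours of $x$ and $x'$.

An exchange obeying the rule on full lines and colours always exists. If $x=(e,k)$ and $x'=(e',k)$, choose a colour $l\ne k$ that is not full and has no used slot on $e\cup e'$. If $x=(e,k)$ and $x'=(e,l)$, choose a good cell $e'\ne e$ that meets $e$, such that neither $e'$ nor its other two lines belong to $F(k,l)$. In both cases take a trade $(P_0,Q_0)$ through $(e,e')$ that avoids $F(k,l)$, and put
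\[
P=(P_0\times\{k\})\cup(Q_0\times\{l\}),\qquad Q=(Q_0\times\{k\})\cup(P_0\times\{l\}).
\]

To \emph{eliminate} $x-x'$ is to replace it by $(Q-x')-(P-x)$. To \emph{split} a signed point $\pm x$, where $x=(e,k)$, is to do the following: choose a colour $l\ne k$ that is not full and has no used slot on $e$, take an exchange for $(x,(e,l))$, and replace $\pm x$ by $\pm(Q-(P-x))$. The root of a splitting consists of $k$ and the lines of $e$. Neither operation changes the image under $\nabla$. After a splitting, the four sites of $x$ are covered by four different points, which have the same sign as $x$ had. Every other site of the exchange is covered once with each sign.

\subsection{The construction of $\A$}\label{elim}

\emph{Round 0.} For each copy of a transfer $u\otimes(k-l)$, apply Lemma~\ref{lift} with the obstacle $F(k,l)$. The root consists of $k$, $l$ and the support of $u$. The signed points $\sum_e\xi(e)\big((e,k)-(e,l)\big)$ have image $u\otimes(k-l)$ under $\nabla$. Let $\Phi$ be the multiset of all these signed points, together with the points $(e,k(e))$, $e\in X_E$. Each site is covered by at most $\pl$ members of $\Phi$. By Lemma~\ref{integral}, every $L$ as in (X3) equals $\nabla\Phi'$ for a submultiset $\Phi'$ of $\Phi$. Call the sites that have been used so far \emph{old}. They include the sites of $X$.

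\emph{Rounds 1 and 2.} Split each member of $\Phi$. Then split each of the resulting points that covers an old site. In this way a member $x$ of $\Phi$ is replaced by a signed set $S_x$. Four points of $S_x$ cover one old site each and have the sign of $x$. We call them \emph{near}, and we call the other points of $S_x$ \emph{far}. Every site of $S_x$ that is not old is covered by one positive and one negative point of $S_x$, and it occurs in no other set $S_{x'}$.

The three sites of a near point that are not old are covered by three distinct far points of the opposite sign, its \emph{neighbours}. They come from the same exchange of Round 2 as the near point. Each such exchange yields only one near point, so different near points have no common neighbour.

\emph{Round 3.} For every positive near point $y$ and every negative near point $y'$ that share an old site, choose an exchange $(P,Q)$ for $(y,y')$. Each near point takes part in at most $\pl$ of these tasks. The negative points of the corresponding elimination are those of $P\setminus\{y\}$. Three of them share one site each with $y'$, and we call these \emph{exposed}. All other sites of $P\setminus\{y\}$ were previously unused.

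\emph{Round 4.} Let $z$ be an exposed point, and let $z^+$ be the neighbour of $y'$ that covers the site common to $z$ and $y'$. Choose an exchange for $(z^+,z)$. The negative points of the corresponding elimination cover only previously unused sites and the other three sites of $z$.

Let $\A$ consist of the negative far points, the negative points of Round 3 that are not exposed, and the negative points of Round 4. By the descriptions above, $\A$ is a packing and covers no old site. By \S\ref{greedy}, the set $X\cup\nabla\A$ is $\delta$-sparse.

It remains to verify (X3). Write $L=\nabla\Phi'$, and replace each $x\in\Phi'$ by $S_x$. Since $L\ge0$, we can match the negative near points at each old site to distinct positive near points at that site. Eliminate the matched differences $y-y'$ as in Round 3. For each exposed point $z$ that appears, the positive point $z^+$ is present, and different points $z$ have different points $z^+$. Eliminate the differences $z^+-z$ as in Round 4.

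We obtain $L=\nabla\Psi^+-\nabla\Psi^-$, where $\Psi^+$ is a multiset of points and $\Psi^-$ is a subset of $\A$. The image under $\nabla$ of the multiset $\Psi^++(\A\setminus\Psi^-)$ is the $\{0,1\}$-vector $L+\nabla\A$. So this multiset is the required packing. \qed

\section{The proof of Lemma~\ref{complete}}

\subsection{A fractional packing}

Let $Z=U\setminus X$. By (X1), this set is $O(n^{2/3})$-balanced. Call a point \emph{inner} if its four sites lie in $Z$. Each good line lies in $O(\e n)$ cells and slots outside $Z$, and each colour has $O(\e n)$ slots outside $Z$. So all but $O(\e n)$ of the $n$ points that cover a given site of $Z$ are inner.

Let $\rho$ be an $O(n^{2/3})$-balanced vector supported on $Z$. Put $\rho'_k=\rho_k-\frac1n\sum_l\rho_l$, let $\mu_k$ be the sum of $\rho'_k$ over the rows, and define a function on all points by
\[
\lambda_\rho(e,k)=\frac1n\Big(\rho_E(e)+\sum_{v\in e}\rho'_k(v)-\frac{2\mu_k}n\Big).
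\]
Then $\mx{\lambda_\rho}\le11\mx\rho/n$. Summing over $k$ gives $\rho_E(e)$. Summing over the $n$ cells on a line $v$, and using the balance of $\rho$, gives
\[
\tfrac1n\partial\rho_E(v)+\rho'_k(v)+O(n^{-1/3})=\rho_k(v)+O(n^{-1/3}).
\]
Let $\lambda_\rho^\circ$ be the restriction of $\lambda_\rho$ to the inner points. Then $\rho-\nabla\lambda^\circ_\rho$ is supported on $Z$, it is exactly as well balanced as $\rho$, and
\[
\mx{\rho-\nabla\lambda_\rho^\circ}\le O(\e)\mx\rho+O(n^{-1/3}).
\]

Start with $\lambda=1/n$ on the inner points, so that $\rho=Z-\nabla\lambda$ has $\mx\rho=O(\e)$. Add $\lambda_\rho^\circ$ to $\lambda$, update $\rho$, and repeat this $\lceil\log n\rceil$ times. We obtain a function $\lambda=(1+O(\e))/n$ on the inner points with $\mx{Z-\nabla\lambda}=O(n^{-1/3})$. Define
\[
\bar y_k=\sum_e\lambda(e,k)\beta(e)+\frac pn\beta(\G).
\]
The matrix $B$ maps the first term to $\psi((\nabla\lambda)_k)=\psi(Z_k)+O(n^{2/3})$. The sum of the first terms over $k$ is $\beta(Z_E)+O(n^{5/3})$. Together with (X1), this proves \eqref{ybar}.

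\subsection{From the fractional packing to a packing}

Let $T_k$ and $y_k$ satisfy \eqref{goal}, and let $Z'$ be $Z$ without the slots $(v,k)$, $v\in T_k$. Since $U$ is $2$-balanced, each line lies in at most two sets $T_k$. So each site of $Z'$ loses only $O(1)$ inner points when we pass to $Z'$.

Form a hypergraph $\mathcal H$ on $Z'$ by keeping each point $x$ with all its sites in $Z'$ independently with probability $n\lambda(x)/2$. We use two kinds of weight functions. For each good line or colour, we weight a point by the number of its sites in which this line or colour occurs. For each colour $k$ and each $j\le h$, we weight $(e,k)$ by $2+\beta(e)_j$, and the points of other colours by $0$. By Hoeffding's inequality we may assume that all degrees are $n/2+O(n^{2/3})$ and that all total weights are within $n^{5/3}$ of their means, which are of order $n^2$.

Apply Theorem~\ref{nibble} with $\Delta=n/2+n^{3/4}$, and put $\zeta=n^{-1/2000}=p^{50}$. We get a packing $M$ that covers $Z'$ apart from a $\zeta$-sparse set. The set $M_k$ of its cells of colour $k$ satisfies
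\[
\mx{\beta(M_k)-\textstyle\sum_e\lambda(e,k)\beta(e)}\le\zeta n .
\]

Now cover the remaining sites of $Z'$ one at a time by points as in (X2), following the greedy rule of \S\ref{greedy} with $\theta=\zeta$. At each step, at most $\pl\sqrt\zeta\,n$ of the $p^3n/2$ candidates are excluded by a site already covered or by a full line or colour. So this succeeds. Add the new points to $M$, which changes each $\beta(M_k)$ by $o(pn)$.

Let $L$ be the set of sites of $X$ that are still uncovered, and put $x_k=y_k-\beta(M_k)$. Then $L_k=U_k-T_k-\partial M_k$ and $L_E=U_E-\sum_kM_k$, so the three equations in (X3) follow from \eqref{goal}. Moreover,
\[
\mx{x_k}\le\mx{y_k-\bar y_k}+\tfrac pn\mx{\beta(\G)}+o(pn)\le3pn .
\]
The union of $\PP\setminus\A$, $M$ and the packing given by (X3) is the required packing. \qed

\section{The proof of Theorem~\ref{rect}}

Complete the rectangle to a Latin square by a row $r_0$, and let $r_1$ be the prescribed row. Apply Lemma~\ref{good} with these two rows, and then Lemmas~\ref{coord} and~\ref{absorb}.

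\subsection{The cells to be removed}

Fix a good row $r_*$, and let $\hat c$ be the symbol in column $c$ of this row. A pair $(c,\hat c)$ is \emph{standard} if the cell $(r_*,c,\hat c)$ is good. We regard a pair $(x,\hat y)$ as an arc $x\to y$ on the set of columns.

A \emph{configuration} for $(M,M')\in\mathcal M^2$ consists of an arc of $M$ and an arc of $M'$ in one of two positions. Either they are $x\to y$ and $y\to z$ respectively and neither is a loop, or they have no column in common and at least one is a loop. There are always $n/40$ configurations with pairwise disjoint sets of columns. Indeed, if both matchings have fewer than $n/3$ loops, then there are $n/4$ configurations of the first type, and each column lies in at most three of them. Otherwise, configurations of the second type can be chosen greedily.

The cells of row $r_1$ are $(r_1,c,\widehat{\pi(c)})$ for a permutation $\pi$ of the columns. By at most $2\e n$ cuts, divide the cycles of $\pi$ into blocks of at most $\lceil1/\e\rceil$ consecutive columns. Select each block independently with probability $\gamma=\e^{1/10}$, and let $I$ be the union of the selected blocks. Then $|I\setminus\pi(I)|\le2\e n$. A configuration lies inside $I$ with probability at least $\gamma^3$. By McDiarmid's inequality we may assume that $\gamma n/2\le|I|\le2\gamma n$ and that
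\begin{equation}\label{config}
\text{each $(M,M')\in\mathcal M^2$ has $\gamma^3n/80$ disjoint configurations inside $I$.}
\end{equation}

Let $\Gamma$ be the set of cells of row $r_1$ whose column lies in $I$ and whose column and symbol are both good. Then $|\Gamma|=|I|-O(\e n)\le n^{1-\sigma}$. We shall colour the set $\mathcal E$ of all cells of the rectangle outside $\Gamma$.

\subsection{Tokens and targets}

Apply \S\ref{pre} with the following omitted colours. Let $O_{r_0}=\K$, let $O_{r_1}$ be any set of $|\Gamma|$ colours, and let $O_r=\emptyset$ for the other bad rows. Match the bad columns to the bad symbols. Let each matched column and symbol omit one common colour from $O_{r_1}$, using a different colour each time.

For the resulting set $U$, every $U_k$ has excess $1$ or $2$, which we call the excess of $k$. The number of colours of excess $2$ is $|I|-O(\e n)$. The vector $\sum_kU_k-\partial U_E$ is a multiset of lines, whose members we call \emph{tokens}. There is a \emph{first} token for each good column and each good symbol, and a \emph{second} token for the column and for the symbol of each cell of $\Gamma$. In particular $U$ is $2$-balanced, and Lemma~\ref{complete} applies.

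We must distribute the tokens so that each colour receives as many pairs as its excess. The total number of tokens is exactly right for this. Let $T_k$ denote the set of tokens that $k$ currently holds. A line is \emph{available} to $k$ if it lies in $U_k\setminus(X_k\cup T_k)$. At all times, all but $O(\e n)$ lines are available to a given colour, and a given good line is available to all but $O(\e n)$ colours.

For each colour we maintain a \emph{target} $t_k\in\ZZ^{V_0}$, of the same excess as $k$, and a vector $y_k\in\ZZ^h$, such that
\begin{equation}\label{inv}
\psi(U_k-t_k)=By_k .
\end{equation}
This equation is preserved if we replace $t_k$ by $t_k-\partial\xi$ and $y_k$ by $y_k+\beta(\xi)$. So we can \emph{move} the target from $t_k$ to $t'_k$ while changing $y_k$ by at most $\|t_k-t'_k\|$ in each coordinate.

Start from $y_k=\lfloor\bar y_k\rfloor$ and $t_k=\psi(U_k)-By_k$. By \eqref{ybar}, $|t_k|_1\le\pl n^{2/3}$. Apply Lemma~\ref{coord}(a) to $t_k$, after setting aside an arbitrary pair if the excess is $2$, and move $t_k$ to a sum of one or two pairs. We then have $\mx{y_k-\bar y_k}\le\pl n^{2/3}$.

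\subsection{Distributing most of the tokens}

We use the following form of Woolbright's argument \cite{Wool}.

\begin{lem}\label{wool}
From $\nu$ matchings of size at least $\nu$ in a bipartite graph, one can select at least $\nu-\sqrt\nu$ disjoint edges, each from a different matching.
\end{lem}

\begin{proof}
Let $M$ be a largest selection, of size $\nu-d$, and let $M_1,\dots,M_d$ be the unused matchings. Let $S_0$ be the set of uncovered vertices on the left side. We construct sets $S_0\subseteq S_1\subseteq\dots\subseteq S_d$ of left vertices such that each vertex of $S_i$ is reached from $S_0$ by an $M$-alternating path. The left vertices of this path lie in $S_i$, and its new edges come from different ones of $M_1,\dots,M_i$.

At least $d+|S_i\setminus S_0|$ edges of $M_{i+1}$ start in $S_i$. By maximality, they all end at vertices covered by $M$. At least $d$ of these vertices have their $M$-partners outside $S_i$, and we add these partners to obtain $S_{i+1}$. Hence $d^2\le|S_d\setminus S_0|\le\nu$.
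\end{proof}

Choose a set $\mathcal F$ of $\lceil\sqrt\e\,n\rceil$ colours of excess $2$. Assign a matching to every colour. A colour in $\mathcal F$ gets the matching of all standard pairs. Any other colour $k$ gets $M(t_k)$ if its excess is $1$ and $M(t_k+r_*)$ if its excess is $2$, in both cases restricted to the lines available to $k$. By Lemma~\ref{wool}, all but $O(\e n)$ colours can draw disjoint pairs of first tokens from their matchings.

A colour outside $\mathcal F$ keeps the pair it has drawn. If its excess is $1$, we move $t_k$ to $T_k$ and call the colour \emph{finished}. If its excess is $2$, we move $t_k$ to $T_k-r_*$ and call the colour \emph{waiting}. These moves change $y_k$ by $O(1)$.

The pairs drawn by the colours of $\mathcal F$ go into a \emph{pool}, and so do all standard pairs of second tokens. The pool thus contains $(c,\hat c)$ for all but $O(\e n)$ columns $c\in I$, and it contains no pair more than twice. The tokens that are neither held nor in the pool can be arranged into $O(\e n)$ pairs. Give these pairs to distinct colours of $\mathcal F$ to which they are available.

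A colour that is neither finished nor waiting is called \emph{short} if it still needs one pair, and \emph{long} if it needs two. There are $O(\e n)$ short colours. Write the long colours as $k_0,\dots,k_J$, where $J=(1+o(1))\sqrt\e\,n$.

\subsection{Distributing the remaining tokens}\label{carry}

We perform steps numbered $j=J,J-1,\dots,1$. Step $j$ finishes $k_j$ and also one short colour, if any is left. So before step $j$ there are at most $j$ short colours. At that time one pair of tokens, the \emph{carry}, is neither held nor in the pool, and it is available to $k_j$. The first carry is taken from the pool.

Let $\I$ be the multiset of the cells of row $r_*$ that correspond to the current pool, and put
\[
D=\beta(U_E)+\beta(\I)-\sum_ky_k .
\]
We have to bring $D$ close to zero. Its initial value satisfies $\mx D\le\pl n^{5/3}$, by \eqref{ybar}. The tokens in the pool have sum $\partial\I-|\I|r_*$. Hence, if the carry is $(c,s)$, equation \eqref{inv} gives
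\[
BD=\psi\Big(\sum_k(t_k-T_k)+|\I|r_*-c-s\Big).
\]
In the sum over $k$, a finished colour contributes $0$, a waiting colour contributes $-r_*$, and any other colour contributes $O(1)$ signed lines. Before step $j$, the size $|\I|$ exceeds the number of waiting colours by $O(j)$. So at that time
\begin{equation}\label{BD}
\mx{BD}=O(j).
\end{equation}

Step $j$ goes as follows.
\begin{description}
\item[Adjust] Let $x=\lfloor D/j\rfloor$. Add $x$ to $y_{k_j}$ and subtract $Bx$ from $t_{k_j}$. This preserves \eqref{inv} and the excess of the target, and by \eqref{BD} we now have $|t_{k_j}|_1\le\pl$. Give the carry to $k_j$.

\item[Finish] Let $k$ be a short colour. By \eqref{config}, there is a configuration for $M(t_{k_j}-T_{k_j})$ and $M(t_k-T_k)$ such that, for each of its columns $c$, the pair $(c,\hat c)$ is in the pool and is available to $k_j$, $k_{j-1}$ and $k$. Indeed, only $O(\sqrt\e\,n)=o(\gamma^3n)$ columns of $I$ fail these conditions. For each column of the configuration, take one copy of its standard pair out of the pool. Give the tokens of the first arc to $k_j$ and those of the second arc to $k$. Move $t_{k_j}$ to $T_{k_j}$ and $t_k$ to $T_k$. If no short colour is left, use any second matching and discard the second arc.

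\item[Carry] By the shape of a configuration, at most one pair of the tokens taken out is left over. It becomes the new carry. If none is left over, take as the carry any pair from the pool that is available to $k_{j-1}$.
\end{description}

The two moves change the vectors $y_k$ by at most $\pl$, and the pool loses at most three pairs. Let $D_j$ be the value of $D$ before step $j$, and $D_0$ its value after step $1$. Then
\[
\mx{D_{j-1}}\le(1-1/j)\mx{D_j}+\pl .
\]
For $j=1$ this gives $\mx{D_0}\le\pl$. For $j>1$ it gives $\mx{D_{j-1}}/(j-1)\le\mx{D_j}/j+\pl/(j-1)$, and so
\[
\mx{D_j}/j\le\mx{D_J}/J+\pl\le n^{0.7}\qquad(1\le j\le J).
\]
Thus $\mx{y_k-\bar y_k}\le2n^{0.7}$ for all $k$.

Give the last carry to $k_0$. Now $k_0$ and the waiting colours need one pair each, and the pool contains exactly as many pairs, at least $\gamma n/3$. Each of these pairs is unavailable to $O(\e n)$ colours, and $O(\e n)$ pairs are unavailable to each colour. So Hall's theorem lets us hand out the whole pool. When a waiting colour $k$ receives the pair of a cell $e\in\I$, we add $\partial e$ to $t_k$ and subtract $\beta(e)$ from $y_k$. This makes $t_k=T_k$ and leaves $D$ unchanged. The pair given to $k_0$ changes $D$ by at most $1$ in each coordinate.

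Finally, add $D$ to $y_{k_0}$. All tokens have been distributed, $\sum_ky_k=\beta(U_E)$, and $\psi(U_k-T_k)=By_k$ for $k\ne k_0$. The same equation for $k_0$ follows by subtracting these from $\psi(\partial U_E)=B\beta(U_E)$. So \eqref{goal} holds, and Lemma~\ref{complete} gives a packing that covers $\mathcal E$. Its colour classes are the required partial transversals. \qed

\section{The proof of Theorem~\ref{square}}

Apply Lemma~\ref{good} with any two rows, and then Lemmas~\ref{coord} and~\ref{absorb}. Apply \S\ref{pre} to the set of all cells, with no omitted colours. Then $U$ is $0$-balanced, so each $U_k$ has excess $0$. Let $\bar y_k$ be given by Lemma~\ref{complete}.

\subsection{A finite abelian group}

Let $\Lambda$ be the lattice of the vectors of excess $0$ in $\ZZ^W$, and let $(r_0,c_0,s_0)$ be a good cell whose lines lie in $W$. A basis $g_1,\dots,g_\nu$ of $\Lambda$ is formed by $r_0+c_0+s_0$ and the differences $w-w_0$. Here $w$ runs through the other lines of $W$, and $w_0\in\{r_0,c_0,s_0\}$ is of the same kind as $w$. Write $|u|_g$ for the sum of the moduli of the coordinates of $u$ in this basis. Then $|u|_g\le2|u|_1$.

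Put $H=4|W|+4$. For each $i$ choose a pair $(c,s)\in M(2Hg_i+c_0+s_0)$, and let
\[
g_i'=\psi(c+s)-c_0-s_0\in\Lambda,\qquad f_i=2Hg_i-g'_i .
\]
Then $|g'_i|_g\le H$ and $\|f_i\|\le\pl$. Since $|\sum_ia_if_i|_g\ge H\sum_i|a_i|$, the vectors $f_i$ generate a sublattice $\Lambda'$ of finite index, and
\begin{equation}\label{sub}
\|u\|\le\pl\,|u|_1\qquad\text{for all }u\in\Lambda'.
\end{equation}
By Hadamard's inequality, $|\Lambda/\Lambda'|\le(3H)^\nu\le e^{\pl}$. We distinguish two cases, according to whether some non-trivial character $\chi$ of $\Lambda/\Lambda'$ satisfies
\begin{equation}\label{char}
|\chi(b_j)-1|<n^{-1/50}\qquad\text{for all }j\le h .
\end{equation}

\subsection{The construction of an orthogonal mate}

Suppose that no non-trivial character satisfies \eqref{char}. Consider the random walk on $\Lambda/\Lambda'$ that stays put with probability $1/2$ and otherwise adds a uniformly chosen vector $\pm b_j$. Its non-trivial eigenvalues lie between $0$ and $1-n^{-1/25}/(4h)$. So after $\pl n^{1/25}$ steps it has positive probability at every element. Each $g_i$ is therefore the sum of at most $\pl n^{1/25}$ vectors $\pm b_j$ and a vector of $\Lambda'$. By \eqref{sub}, $\|g_i\|\le\pl n^{1/25}$. If $u\in\Lambda$ and $u=\partial\xi$, then $u=\psi(u)=B\beta(\xi)$. Hence
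\begin{equation}\label{solve}
\text{every $u\in\Lambda$ equals $Bx$ for some $x\in\ZZ^h$ with $\mx x\le n^{1/20}\mx u$.}
\end{equation}

Apply this to $\psi(U_k)-B\lfloor\bar y_k\rfloor$. By \eqref{ybar}, we obtain $y_k\in\ZZ^h$ with $\psi(U_k)=By_k$ and $\mx{y_k-\bar y_k}\le n^{0.72}$. The vector $D=\beta(U_E)-\sum_ky_k$ satisfies $BD=0$ and $\mx D\le2n^{1.72}$.

Let $J=\lceil n^{0.85}\rceil$ and $x=\lfloor D/J\rfloor$. Then $\mx{Bx}\le3h$, so by \eqref{solve} we have $Bx=Bx'$ for some $x'\in\ZZ^h$ with $\mx{x'}\le\pl n^{0.05}$. Add $x-x'$ to $J$ of the vectors $y_k$, and add $D-J(x-x')$ to one more. These corrections lie in the kernel of $B$, their sum is $D$, and their entries have modulus at most $\pl n^{0.9}$. So \eqref{goal} holds with $T_k=\emptyset$. By Lemma~\ref{complete}, some packing covers all cells, and this is an orthogonal mate.

\subsection{The construction of an approximate character}

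Suppose instead that a non-trivial character $\chi$ satisfies \eqref{char}. Regard it as a character of $\Lambda$. The vectors $g_1,\dots,g_\nu,c_0,s_0$ form a basis of $\ZZ^W$, so we can extend $\chi$ to $\ZZ^W$. Put $\phi(v)=\chi(\psi(v))$ for the good lines and $\phi(v)=1$ for the bad ones. For every good cell $e=(r,c,s)$,
\[
|\phi(r)\phi(c)\phi(s)-1|=|\chi(B\beta(e))-1|\le hn^{-1/50}\le\e ,
\]
and there are at most $2\e n^2$ bad cells. It remains to show that the means $\mu_R,\mu_C,\mu_S$ of $\phi$ over the rows, the columns and the symbols have modulus at most $\sqrt\e$.

Averaging over the cells of a good row $r$ gives $\phi(r)\mu_C=\overline{\mu_S}+O(\e)$. The analogous equations hold for the good columns and symbols. So the moduli of the three means agree up to $O(\e)$.

Suppose that one of them exceeds $\sqrt\e$. Then these equations show that $\phi$ is within $O(\sqrt\e)$ of a constant on the good lines of each kind. Hence each $\chi(g_i)$ has an argument $\theta_i=O(\sqrt\e)$. Write $g'_i=\sum_jg'_{ij}g_j$. Since $\chi(f_i)=1$, the number $2H\theta_i-\sum_jg'_{ij}\theta_j$ is a multiple of $2\pi$. It is also $o(1)$, so it vanishes. For an index $i$ with $|\theta_i|$ maximal we get $2H|\theta_i|\le H|\theta_i|$. So all $\theta_i$ are zero and $\chi$ is trivial on $\Lambda$, which is a contradiction. Thus $\phi$ is an approximate character. \qed

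\end{document}
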